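\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Aa{\mathcal{A}}
\def\Dd{\mathcal{D}}
\def\Ee{\mathcal{E}}
\def\Gg{\mathcal{G}}
\def\Ll{\mathcal{L}}
\def\Nn{\mathcal{N}}
\def\Rr{\mathcal{R}}
\def\Ss{\mathcal{S}}
\def\Ww{\mathcal{W}}
\def\Yy{\mathcal{Y}}
\def\Zz{\mathcal{Z}}
\def\II{\mathrm{II}}
\def\eps{\varepsilon}
\def\p{\partial}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}

\newtheorem{thmintro}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{qtn}[thm]{Question}

\title{Loop period maps and the Willmore spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
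\maketitle

\begin{abstract}
We prove that the closed Willmore surfaces of a given genus in $\R^n$ have only finitely many energies below any given bound. Nothing is assumed on the conformal class or on the Morse index. We also prove that the energy of a Willmore sphere is a multiple of $4\pi$, in every codimension. The main tool is a holomorphic period map with values in a loop period domain, for which concentration of energy is a collision of finitely many poles.
\end{abstract}

\section*{Introduction}

The conformal Gauss map of a Willmore surface is a harmonic map, but its target is not compact and has an indefinite metric. In this paper we replace it by a holomorphic period map, as Daniel \cite{Dan} did for harmonic bundles. We deduce that the critical values of the Willmore functional in a given genus do not accumulate.

\subsection{Critical values of the Willmore functional}

Let $f:\Sigma\to\R^n$ be a smooth immersion of a closed connected oriented surface, with second fundamental form $\II$ and mean curvature vector $H=\frac12\Tr\II$. It is a \emph{Willmore surface} if it is a critical point of
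$$W(f)=\int_\Sigma |H|^2\,dA.$$
The \emph{Willmore spectrum} $\Ww_{g,n}$ is the set of energies $W(f)$ of Willmore surfaces of genus $g$ in $\R^n$.

In genus $0$ and low codimension, the spectrum is contained in $4\pi\Z$. This follows from the classification of Willmore spheres, due to Bryant \cite{Bry} for $n=3$; see Ejiri \cite{Eji} and Montiel \cite{Mon} for $n=4$. A new type of Willmore sphere appears for $n=5$ \cite{MWW}.

In any genus, the \L ojasiewicz--Simon inequality of Chill, Fa\v{s}angov\'a and Sch\"atzle \cite{CFS} shows that $W$ is locally constant on the set of Willmore immersions. The spectrum is therefore finite in every range of energies where this set is compact modulo M\"obius transformations and reparametrizations. Such compactness is known at low energy \cite{KS,BR}. In general, energy may concentrate at points and the conformal class may degenerate. The first phenomenon is analyzed by Bernard and Rivi\`ere \cite{BR}, the second by Laurain and Rivi\`ere \cite{LR}, Martino \cite{Mar}, and Li, Yin and Zhou \cite{LYZ}. These works describe the limit of $W(f_k)$ along a sequence of Willmore surfaces. They leave open whether $W(f_k)$ is eventually equal to its limit.

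\begin{qtn}\label{qtn}
Is $\Ww_{g,n}$ a closed discrete subset of $\R$?
\end{qtn}

This is the Willmore counterpart of the conjecture of Simon and Lin on the energies of harmonic spheres in a compact analytic manifold; see Rupflin \cite{Rup1,Rup2}.

\subsection{Summary of our results}

We answer question \ref{qtn} in every genus and codimension.

\begin{thmintro}\label{thmA}
For all $g\geq0$, $n\geq3$ and $c>0$, the set $\Ww_{g,n}\cap[0,c]$ is finite.
\end{thmintro}

The genus has to be fixed, since the minimum of $\Ww_{g,n}$ tends to $8\pi$ from below as $g\to\infty$ \cite{KLS}. The non-orientable case follows by passing to the double cover. In genus $0$ we have a more precise statement.

\begin{thmintro}\label{thmB}
For every $n\geq 3$, the energy of a Willmore sphere in $\R^n$ belongs to $4\pi\Z$.
\end{thmintro}

The period map is defined in section \ref{sec_per}. In section \ref{sec_det} we show that the energy of a disc is a boundary term plus the number of poles of the period map. We also show that the boundary term obeys the first variation formula of the energy, even when the meromorphic data inside the disc come from no surface. Hence we never have to analyze the bubbles that form at a point. Theorem \ref{thmB} is proved in subsection \ref{spheres}.

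Section \ref{sec_neck} describes the period map on a cylinder of length $2L$ by equations which are analytic in $e^{-L/M}$ and $Le^{-L/M}$, for some integer $M$. Section \ref{sec_deg} proves that this description applies to degenerating Willmore surfaces. In section \ref{sec_fin} we place any sequence of bounded energy, after extraction, in a family definable in $\R_{\mathrm{an,exp}}$. The energy is constant on each of its finitely many cells, and theorem \ref{thmA} follows.

\subsection{Further remarks}

\paragraph{Origin of the ingredients}
We take two ideas from \cite{Dan}. A circle of flat connections gives a holomorphic horizontal map to an open orbit of a real loop group, which can be treated like a period map of Hodge theory. The energy is the curvature of the determinant line along this map.

For compact targets, the construction goes back to Uhlenbeck \cite{Uhl} and Segal \cite{Seg}. Meromorphic potentials are due to Dorfmeister, Pedit and Wu \cite{DPW}, and H\'elein \cite{Hel} applied them to Willmore surfaces. The proof of theorem \ref{thmB} is a short adaptation of the relation between energy and degree for harmonic spheres in unitary groups \cite{Val,Seg}. Letting poles collide is the idea of Drinfeld's quasi-maps.

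On a cylinder we untwist the monodromy as Schmid does \cite{Sch}. Parameters of the form $t\log t$ occur in the same way in Traizet's work on opening nodes \cite{Tra}, and o-minimality was applied to classical period maps in \cite{BKT}. The role of residues in Willmore necks was found in \cite{LR}, and three-circle estimates for these necks are developed in \cite{LYZ}.

\paragraph{What is not proved}
Theorem \ref{thmA} gives no bound on the number of energies, and we only treat unbranched immersions. Our definable family may contain points which are not Willmore surfaces. Hence we do not prove that the space of Willmore surfaces of bounded genus and energy has finitely many components.

\tableofcontents

\section{The period map of a Willmore surface}\label{sec_per}

This section fixes notation and recalls how a Willmore surface produces a circle of flat connections.

\subsection{Harmonic currents}

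\subsubsection{Definition and first variation}

Let $\alpha$ be a $1$-form on a Riemann surface $X$, with values in $M_N(\R)$. We write $\alpha'$ and $\alpha''$ for its components of type $(1,0)$ and $(0,1)$.

\begin{defn}
The form $\alpha$ is a \emph{harmonic current} if $d\alpha+\alpha\wedge\alpha=0$ and $d(\alpha'-\alpha'')=0$. It is \emph{conformal} if the holomorphic quadratic differential $\Tr(\alpha'\otimes\alpha')$ vanishes. Its \emph{energy} is
$$\Ee(\alpha,X)=\frac1{8\pi i}\int_X\Tr(\alpha'\wedge\alpha'').$$
\end{defn}

The two equations form an elliptic system. They amount to $d\alpha'=d\alpha''=-\frac12\alpha\wedge\alpha$, hence to the flatness of $d+\alpha_\lambda$ for all $\lambda\in\C^*$, where
$$\alpha_\lambda=\tfrac12(1-\lambda^{-1})\alpha'+\tfrac12(1-\lambda)\alpha''.$$

Let $\alpha_t=u_t^{-1}du_t$ be a family of conformal harmonic currents on a compact surface $X$. The complex structure may vary away from $\p X$. Then
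\begin{equation}\label{firstvar}
\frac d{dt}\Ee(\alpha_t,X)=-\frac1{8\pi i}\int_{\p X}\Tr\big(u^{-1}\p_tu\,(\alpha'-\alpha'')\big).
\end{equation}
Indeed, the variation of the complex structure is paired with $\Tr(\alpha'\otimes\alpha')$ and its conjugate, so it contributes nothing. For a fixed structure, put $\xi=u^{-1}\p_tu$. The derivative of $\Tr(\alpha'\wedge\alpha'')$ is
$$-\Tr\big((d\xi+[\alpha,\xi])\wedge(\alpha'-\alpha'')\big)=-d\Tr\big(\xi(\alpha'-\alpha'')\big).$$

\subsubsection{The current of a Willmore surface}

Write $\R^{n+1,1}=\R o\oplus\R^n\oplus\R\infty$, where $o$ and $\infty$ are null vectors orthogonal to $\R^n$, with $\langle o,\infty\rangle=-1$. A point $x\in\R^n$ lifts to the null vector $\hat x=o+x+\frac12|x|^2\infty$. M\"obius transformations act through $O(n+1,1)$. The generator of the dilations is diagonalizable, with eigenvalues $0$ and $\pm1$.

For a normal vector $\nu$ of an immersion $f$, put $\tilde\nu=\nu+\langle\nu,f\rangle\infty+\langle\nu,H\rangle\hat f$. This identifies the normal bundle isometrically with a subbundle $V^\perp$ of $\Sigma\times\R^{n+1,1}$. Its orthogonal $V$ contains $\hat f$ and the image of $d\hat f$; it is the \emph{conformal Gauss map}. If $S^\circ_\nu$ denotes the trace-free shape operator, differentiation gives
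\begin{equation}\label{dnu}
d\tilde\nu=\widetilde{\nabla^\perp\nu}-d\hat f\circ S^\circ_\nu+\langle\nu,\nabla^\perp H\rangle\hat f.
\end{equation}

Let $\Pi$ be the orthogonal projection on $V^\perp$ and let $u=1-2\Pi$. The \emph{current of $f$} is
$$\alpha=u^{-1}du=2[\Pi,d\Pi].$$
It takes values in $\mathfrak{so}(n+1,1)$, and a M\"obius transformation changes it by conjugation. The immersion is Willmore if and only if $V$ is a harmonic map \cite{Bry,Eji}, that is, if and only if $\alpha$ is a harmonic current.

By \eqref{dnu}, $\Tr(\alpha\otimes\alpha)=-4\Tr(d\Pi\otimes d\Pi)$ is $-4|\II^\circ|^2$ times the induced metric. So $\alpha$ is conformal and $\Tr(\alpha'\wedge\alpha'')=4i|\II^\circ|^2dA$. Since $|\II^\circ|^2=2|H|^2-2K$, we get
\begin{equation}\label{WE}
W(f)=\pi\,\Ee(\alpha,\Sigma)+2\pi\chi(\Sigma).
\end{equation}
For $x\in\R^{n+1,1}$, let $\sigma_x$ be the normal field corresponding to $\Pi x$. The definitions give
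\begin{equation}\label{wronsk}
\begin{gathered}
\langle\alpha x,y\rangle=2\langle\nabla^\perp\sigma_x,\sigma_y\rangle-2\langle\sigma_x,\nabla^\perp\sigma_y\rangle,\\
\sigma_\infty=-H,\qquad \sigma_o=-f^\perp-\tfrac12|f|^2H.
\end{gathered}
\end{equation}

\subsection{The period domain}

Let $\Lambda=H^1(S^1,M_N(\C))$, with variable $\lambda$. It is a Hilbert space and a Banach algebra. Let $\Lambda^+$ and $\Lambda^-$ be the subalgebras of loops with Fourier series in degrees $\geq0$ and $<0$. Let $\Omega$ be the real subalgebra of loops with values in $M_N(\R)$ that vanish at $\lambda=1$. The projection $\Omega\to\Lambda^-$ is a real isomorphism, so that
$$\Lambda=\Lambda^-\oplus\Lambda^+=\Omega\oplus\Lambda^+.$$
We write $\Gg$, $\Gg^+$, $\Gg^-$, $\Gg_\R$ for the groups of invertible elements of the monoids $\Lambda$, $\Lambda^+$, $1+\Lambda^-$, $1+\Omega$. Both $\Gg^-$ and $\Gg_\R$ meet $\Gg^+$ trivially.

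A loop $\Phi$ \emph{factors} if $\Phi=\Phi_-\Phi_+$ with $\Phi_\pm\in\Gg^\pm$. By the inverse function theorem, this is an open condition and the factors are analytic in $\Phi$. We also write $[\Phi]_-$ for $\Phi_-$. Likewise, a loop $G$ close to $1$ lies in $[G]_\R\,\Gg^+$ for a unique $[G]_\R\in\Gg_\R$, which is real analytic in $G$.

\begin{defn}
The \emph{period domain} $\Dd$ is the open orbit of $\Gg_\R$ through the base point of $\check\Dd=\Gg/\Gg^+$. A \emph{frame} of a harmonic current $\alpha$ is a possibly multivalued map $\Phi:X\to\Gg_\R$ with $\Phi^{-1}d\Phi=\alpha_\lambda$. Its class in $\Dd$ is the \emph{period map}.
\end{defn}

A frame which equals $1$ at some point extends holomorphically to $\lambda\in\C^*$.

A smooth map $G:X\to\Gg$ has a holomorphic class in $\check\Dd$ when $G^{-1}\bar\p G$ takes values in $\Lambda^+$. We call $G$ \emph{horizontal} if, in addition, $G^{-1}\p G$ takes values in $\lambda^{-1}\Lambda^+$. Both conditions are unchanged by right multiplication with a smooth map to $\Gg^+$.

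\begin{lem}\label{horiz}
A map to $\Gg_\R$ is horizontal if and only if it is a frame of a harmonic current. A map $G$ to $\Gg^-$ has a holomorphic class if and only if it is holomorphic. It is horizontal if and only if $G^{-1}dG=\lambda^{-1}\eta$, for a holomorphic form $\eta$ independent of $\lambda$.
\end{lem}

\begin{proof}
Let $\Phi$ be horizontal, with values in $\Gg_\R$. Then $\Phi^{-1}\p\Phi$ is the complex conjugate of $\Phi^{-1}\bar\p\Phi$, so it only involves the degrees $-1$ and $0$. It vanishes at $\lambda=1$, hence has the form $\frac12(1-\lambda^{-1})\alpha'$. The converse is clear. The statements on $\Gg^-$ hold because $G^{-1}dG$ takes values in $\Lambda^-$.
\end{proof}

\begin{rem}
For a Willmore surface, $\Phi$ is an isometry of the Krein space $L^2(S^1,\C^{n+1,1})$. The period map records the image under $\Phi$ of the Hardy subspace, as in \cite{Dan}. The real form is different here, and the defect space of the shift is indefinite.
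\end{rem}

\section{The determinant line}\label{sec_det}

We now express the energy through the poles of the period map in the open cell $\Gg^-\subset\check\Dd$. We then show that the resulting formula can be differentiated when the poles move.

\subsection{Energy and poles}

Where a frame $\Phi$ factors, write $\Phi_-^{-1}d\Phi_-=\lambda^{-1}\eta$ and $\Phi_+=(1+\lambda\chi+\cdots)b$, with $b=\Phi_+|_{\lambda=0}$. We define the $(1,0)$-form
$$\vartheta=\Tr(\chi\eta).$$
Comparing coefficients in $\alpha_\lambda=\lambda^{-1}\Phi_+^{-1}\eta\Phi_++\Phi_+^{-1}d\Phi_+$ gives $\alpha'=-2b^{-1}\eta b$ and $\alpha''=-2b^{-1}(\bar\p\chi)b$. Hence
\begin{equation}\label{dtheta}
\Tr(\alpha'\wedge\alpha'')=-4\,d\vartheta.
\end{equation}

\begin{prop}\label{poles}
Let $\alpha$ be a harmonic current on a connected surface, with a single-valued frame $\Phi$ equal to $1$ at some point. The points where $\Phi$ does not factor form a closed discrete set. Each such point $p$ has an integer multiplicity $m_p\geq1$, and $\Phi_-$ has a pole of order at most $m_p$ at $p$. If $X$ is a compact domain whose boundary avoids these points, then
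$$\Ee(\alpha,X)=\sum_{p\in X}m_p-\frac1{2\pi i}\int_{\p X}\vartheta.$$
\end{prop}

\begin{proof}
Let $P_+$ be the projection of $L^2(S^1,\C^N)$ on the Hardy space, let $P_-=1-P_+$, and let $T(\Phi)$ be the Toeplitz operator $P_+\Phi$ on the Hardy space. It is Fredholm of index $0$, and it is invertible exactly when $\Phi$ factors (\cite{PS}, chapter 8).

On a small disc, the Cauchy transform and a Neumann series give a smooth map $g$ to $\Gg^+$ with $\bar\p g=-\frac12(1-\lambda)\alpha''g$. Then $\Psi=\Phi g$ is holomorphic, and $\xi=\Psi^{-1}d\Psi=\lambda^{-1}\xi_{-1}+\xi_0+\cdots$. So $T=T(\Psi)=T(\Phi)T(g)$ is a holomorphic Fredholm family. By theorem \ref{GSthm} and connectedness, it is invertible off a discrete set. We define $m_p$ to be the trace of the residue of $T^{-1}dT$ at $p$.

Off this set, $\Psi=\Phi_-\Psi_+$ with $\Psi_+=\Phi_+g$, and $T^{-1}=\Psi_+^{-1}P_+\Phi_-^{-1}$. For a constant vector $v$ we have $T^{-1}v=\Psi_+^{-1}v$. Theorem \ref{GSthm} thus bounds the order of the pole of $\Phi_-=\Psi\Psi_+^{-1}$ by $m_p$.

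Next, $dT=T\,T(\xi)+P_+\Psi P_-\xi$. Since $P_+\Phi_-^{-1}P_-=0$, we obtain $T^{-1}dT=T(\xi)+R$, where
$$Rh=\Psi_+^{-1}P_+\big(\Psi_+\lambda^{-1}\xi_{-1}h(0)\big).$$
The operator $R$ has finite rank, with trace
$$\Tr\big(\Psi_+^{-1}\p_\lambda\Psi_+\,\xi_{-1}\big)\big|_{\lambda=0}
=\Tr\big(\p_\lambda\Psi_+\Psi_+^{-1}\eta\big)\big|_{\lambda=0}
=\vartheta-\tfrac12\Tr\big(\p_\lambda g\,g^{-1}\alpha'\big)\big|_{\lambda=0}.$$
As $T(\xi)$ is holomorphic, $\vartheta$ is the sum of a smooth form and of a meromorphic form with residue $m_p$. We conclude by \eqref{dtheta} and Stokes' formula.
\end{proof}

\begin{rem}
The divisor $\sum m_p\,p$ is that of the canonical section $\det T$ of the determinant line, and $\vartheta$ is a connection form in the trivialization by this section. Proposition \ref{poles} is thus a local form of the relation between energy and curvature in section 3 of \cite{Dan}.
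\end{rem}

\subsection{Willmore spheres}\label{spheres}

On a sphere, proposition \ref{poles} and \eqref{WE} already give $W\in\pi\Z$. The orthogonal structure and the relation $u^2=1$ each provide a further factor $2$.

\begin{proof}[Proof of theorem \ref{thmB}]
We may enlarge $n$ so that $n\geq5$. The normal bundle of the sphere is stably trivial of rank at least $3$, hence trivial. The bundle $V\cong TS^2\oplus\R^{1,1}$ is trivial too. So $u=Fu_0F^{-1}$, with $u_0=u(z_0)$ and $F:S^2\to O(n+1,1)$. The map $F$ is null-homotopic, since $\pi_2$ of a Lie group vanishes. Thus $u$ is null-homotopic through maps with values in orthogonal involutions.

Let $\Theta=\frac1{24\pi^2}\Tr(g^{-1}dg)^3$. Its integral over a map $S^3\to SO(n+2,\C)$ is an even integer, because $\pi_3(SO(N))\to\pi_3(SU(N))$ is multiplication by $2$ for $N\geq5$. Inversion changes the sign of $\Theta$, so $\Theta$ vanishes on any family of involutions, and on its left translates.

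Let $\Phi$ be the frame with $\Phi(z_0)=1$. For $\lambda=e^{it}$, $0\leq t\leq\pi$, it is a homotopy from $1$ to $u_0^{-1}u$. Following it by the null-homotopy above, we get a map from $S^3$. Hence $\int_{S^2\times[0,\pi]}\Phi^*\Theta$ is even.

To compute this integral, put $Y=\Phi^{-1}\p_t\Phi$, so that $\p_t\alpha_\lambda=dY+[\alpha_\lambda,Y]$. An integration by parts gives
$$\int_{S^2}\Tr(\alpha_\lambda\wedge\alpha_\lambda Y)=\int_{S^2}\Tr(\alpha_\lambda\wedge\p_t\alpha_\lambda)=\frac i2(1-\cos t)\int_{S^2}\Tr(\alpha'\wedge\alpha'').$$
Since $\Phi^*\Theta=\frac1{8\pi^2}\Tr(\alpha_\lambda\wedge\alpha_\lambda Y)\wedge dt$, the integral is $\pm\frac12\Ee(\alpha,S^2)$. So $\Ee(\alpha,S^2)\in4\Z$, and we conclude by \eqref{WE}.
\end{proof}

\subsection{First variation across the poles}

\begin{prop}\label{across}
Let $\alpha_t$ be trace-free harmonic currents on an annulus around $\gamma=\{|z|=r\}$, depending analytically on a real parameter $t$ in the $H^2$ norm. Assume that the frames $\Phi_t$, normalized at a fixed point $z_0$, are single-valued and factor near $\gamma$. Assume that $Q_t\Phi_{t,-}$ extends holomorphically inside $\gamma$, where the $Q_t$ are monic polynomials, analytic in $t$, with roots inside $\gamma$. Then, for any smooth family $u_t$ with $u_t^{-1}du_t=\alpha_t$,
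$$\int_\gamma\Tr\big(u^{-1}\p_tu\,(\alpha'-\alpha'')\big)=4\frac d{dt}\int_\gamma\vartheta.$$
\end{prop}

For a smooth family of currents on the whole disc, this is the first variation of the formula in proposition \ref{poles}. The point is that no extension of $\alpha_t$ is assumed.

\subsubsection{A gauge identity}

For an invertible matrix $g$ depending on $z,t,\lambda$, we consider the $1$-form in $z$
$$\iota(g)=\Tr\big(g^{-1}\p_tg\;\p_\lambda(g^{-1}dg)\big).$$
Let $g=\Psi h$, and put $\xi=\Psi^{-1}d\Psi$, $X=\p_th\,h^{-1}$ and $Y=\p_\lambda h\,h^{-1}$. Then
$$\iota(g)=\Tr\big((\Psi^{-1}\p_t\Psi+X)(\p_\lambda\xi+dY+[\xi,Y])\big).$$
The operator $d+[\xi,\cdot]$ sends $\Psi^{-1}\p_t\Psi$ to $\p_t\xi$. Hence, modulo exact forms,
\begin{equation}\label{gauge}
\iota(\Psi h)\equiv\iota(\Psi)-\Tr(Y\p_t\xi)+\Tr\big(X(\p_\lambda\xi+dY+[\xi,Y])\big).
\end{equation}
In particular, $\iota(Ch)\equiv\iota(h)$ if $C$ does not depend on $z$.

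\subsubsection{Vanishing of the residues}

\begin{lem}\label{residue}
Let $t$ range over a complex disc, and let $Q_t$ be monic polynomials, holomorphic in $t$, with roots in $|z|<r$. Let $g(z,t,\lambda)$ have determinant $1$, with $Q_tg$ holomorphic for $|z|<r$ and $\lambda\in\mathbb{CP}^1\setminus\{0\}$. Assume that $g=1$ at $\lambda=\infty$, and that $g^{-1}dg=\lambda^{-1}\eta$ with $\eta$ independent of $\lambda$. Then the sum of the residues of $\iota(g)$ is zero.
\end{lem}

\begin{proof}
The sum is holomorphic in $t$, so we may restrict $t$ to a disc on which the distinct roots of $Q_t$ are holomorphic and do not meet. Let $K$ be the field of meromorphic functions on this disc. Fix a root $z_1(t)$ and put $x=z-z_1(t)$. The derivation $\p_t$ is still taken at fixed $z$. The function
$$J=\lambda^2\Res_{x=0}\iota(g)=-\Res_{x=0}\Tr(g^{-1}\p_tg\;\eta)$$
is entire in $\lambda^{-1}$ and vanishes at $\lambda=\infty$. It is enough to show that $J$ belongs to $K(\lambda)$ and has no pole at $\lambda=0$.

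Let $m=\deg Q_t$. Consider the equation $dv=\lambda^{-1}v\eta$ for formal row vectors $v=\sum_{j\geq-m}v_jx^j$. It is a linear system over $K(\lambda)$, in which each equation involves finitely many unknowns. Let $P$ be the $K(\lambda)$-vector space generated by the unknowns, modulo the equations. The solutions over an extension field $E$ form the space $\mathrm{Hom}(P,E)$. For $E=K((\lambda^{-1}))$, the rows of $g$ are a basis of it. So $\dim P=N$, and there is a fundamental solution $g_0\in GL_N(K(\lambda)((x)))$. Since $gg_0^{-1}$ is independent of $x$, we get $J=\lambda^2\Res\iota(g_0)\in K(\lambda)$.

Put $R=K[[\lambda]]$, $K'=K((\lambda))$ and $R((x))=R[[x]][x^{-1}]$. We claim that
$$g_0=\Psi h,\qquad\Psi\in GL_N(K'[[x]]),\quad h\in GL_N(R((x))).$$
This is the properness of the affine Grassmannian; here is a direct proof. Let $\Ll'$ be the $K'[[x]]$-lattice spanned by the rows of $g_0$, and let $\Ll=\Ll'\cap R((x))^N$. For large $l$ we have $x^lR[[x]]^N\subset\Ll\subset x^{-l}R[[x]]^N$, so $\Ll$ is finitely generated over $R[[x]]$. It spans $\Ll'$: truncate an element of $\Ll'$ modulo $x^l$ and multiply it by a power of $\lambda$. The finitely generated $R$-module $\Ll/x\Ll$ embeds in $\Ll'/x\Ll'\cong(K')^N$, so it has $N$ generators. By Nakayama's lemma, $\Ll$ has $N$ generators. We take them as the rows of $h$, which proves the claim.

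Now apply \eqref{gauge}. The form $\iota(\Psi)$ has no pole at $x=0$. The matrices $X$, $Y$ and $\lambda\xi=h\eta h^{-1}-\lambda\,dh\,h^{-1}$ have coefficients in $R((x))$. Hence $J\in R$.
\end{proof}

\begin{proof}[Proof of proposition \ref{across}]
Since $\Phi$ is holomorphic for $\lambda\in\C^*$, the relation $\Phi=\Phi_-\Phi_+$ extends $\Phi_-$ to $\lambda\neq0$ and $\Phi_+$ to $\lambda\neq\infty$. Both have determinant $1$. Along $\gamma$, all this extends to nearby complex values of $t$. Cauchy's formula for $Q_t\Phi_-$ then shows that $g=\Phi_-$ satisfies the assumptions of lemma \ref{residue}. So $\int_\gamma\iota(\Phi_-)=0$.

Let $I(\lambda)=\int_\gamma\iota(\Phi)$. By \eqref{gauge}, with $\Psi=\Phi_-$ and $h=\Phi_+$,
$$I(\lambda)=\int_\gamma\Tr\big(-\lambda^{-1}Y\p_t\eta-\lambda^{-2}X\eta+X\,dY+\lambda^{-1}X[\eta,Y]\big).$$
Thus $I\,d\lambda$ has a pole of order at most $2$ at $0$. We have $Y|_{\lambda=0}=\chi$ and $\p_\lambda X=\p_tY+[Y,X]$. The residue is therefore
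$$c_1=-\int_\gamma\Tr(\chi\,\p_t\eta+\p_t\chi\,\eta)=-\frac d{dt}\int_\gamma\vartheta.$$
The form $I\,d\lambda$ is real on the unit circle, so its pole at $\infty$ has order at most $2$ as well. Hence $I=c_0+c_1\lambda^{-1}+c_2\lambda^{-2}$. As $\Phi=1$ at $\lambda=1$, we have $I(1)=0$, and so $I(-1)=-2c_1$.

Finally, $u$ is the value of $u(z_0)\Phi$ at $\lambda=-1$, and the factor $u(z_0)$ does not change $I$. So $I(-1)=\frac12\int_\gamma\Tr(u^{-1}\p_tu\,(\alpha'-\alpha''))$.
\end{proof}

\section{The period map on a long cylinder}\label{sec_neck}

On a cylinder the period map has monodromy, and counting poles is not enough. We untwist the monodromy and obtain analytic equations relating the two ends.

\subsection{Statement}

Fix a diagonalizable matrix $D\in M_N(\R)$ with integer eigenvalues, a number $0<\delta\leq\frac12$ and an integer $M>1/\delta$. Note that $M\geq3$. A matrix or a loop $X$ splits into \emph{weights} $X=\sum X_h$, with $[D,X_h]=hX_h$. We put
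$$X^{[s]}=e^{-sD}Xe^{sD}=\sum e^{-sh}X_h.$$

Let $\zeta=s+i\theta\in\C/2\pi i\Z$, and let $Z_L$ be the cylinder $|s|\leq L$, with $L\geq3$. The \emph{ends} of a current $\alpha$ on $Z_L$ are the currents
$$\beta^\pm(\zeta)=\alpha(\zeta\pm L)^{[\pm L]}$$
on the \emph{collars} $0\leq\mp s\leq2$. We write $\Aa^\pm$ for the half-collars $1\leq\mp s\leq2$.

Let $\Yy$ be the real Hilbert space of tuples $y=(C^+,C^-,B,\Gamma,\tau,\rho)$ such that:
\begin{itemize}
\item $C^+\in\Omega$ has weights $\geq0$, and $C^-\in\Omega$ has weights $\leq0$;
\item $B\in i\Omega$ has weight $0$, $\Gamma\in\Lambda^-$, and $\tau,\rho\in\R$.
\end{itemize}
We say that $y$ has \emph{length} $L$ if $\tau=e^{-L/M}$ and $\rho=L\tau$.

\begin{prop}\label{neck}
There are $\eps_2,\eps_3>0$ and real analytic maps $\Nn(\beta,y)$ and $\Rr(\beta,y)$, defined for pairs $\beta=(\beta^+,\beta^-)$ of continuous forms with $\|\beta\|_{C^0}<\eps_2$ and for $\|y\|<\eps_2$. The map $\Nn$ takes values in a Hilbert space, and $\Rr$ in the $H^3$ forms on $\Aa^+\sqcup\Aa^-$. They have the following properties.
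\begin{enumerate}
\item At every point, $\p_y\Nn$ has finite-dimensional kernel and closed range.
\item Suppose that $\beta^\pm$ are harmonic, that $y$ has length $L$ and that $\Nn(\beta,y)=0$. Then $\beta=\Rr(\beta,y)$ on $\Aa^\pm$, and $\beta^\pm$ are the ends of a harmonic current on $Z_L$. This current depends smoothly on the data, and has a frame with $\Phi(\pm L)^{[\pm L]}=1+C^\pm$.
\item Let $\alpha_k$ be harmonic currents on $Z_{L_k}$, with $L_k\to\infty$ and
$$|\alpha_k^{[s]}|\leq\eps_3e^{-\delta(L_k-|s|)}.$$
Then, for large $k$, $\alpha_k$ is obtained as in 2, with $\|\beta_k\|_{C^0},\|y_k\|\leq\eps_2/2$. The sequence $y_k$ is relatively compact.
\end{enumerate}
\end{prop}

\subsection{The equations}

We define a list of quantities that are analytic in $(\beta,y)$ near $0$. Let $F^\pm(\theta)$ solve $F^{-1}dF=\beta^\pm_\lambda$ along $s=0$, with $F^\pm(0)=1+C^\pm$. Put
$$A^\pm=\frac1{2\pi i}\log\big(F^\pm(2\pi)F^\pm(0)^{-1}\big)\in i\Omega,$$
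$$\tilde B=B+\sum_{h>0}\tau^{Mh-1}(A^-_h+A^+_{-h}),\qquad A=\tau\tilde B.$$
Write $e^{2\rho\tilde B}=pq^{-1}$, with $p$ and $q$ close to $1$, where $p-1$ has weights $\geq0$ and $q-1$ has weights $<0$. Put
$$U^0=e^{\rho\tilde B}qe^{-\rho B},\qquad U^+=\sum_{h\geq0}\tau^{Mh}p_h\,e^{-\rho B},\qquad U^-=\sum_{h\geq0}\tau^{Mh}q_{-h}\,e^{-\rho B},$$
$$\Psi^\pm(\theta)=\big[e^{-i\theta D}(U^\pm)^{-1}e^{-i\theta A^\pm}F^\pm(\theta)e^{i\theta D}\big]_-.$$
The functions $\Psi^\pm$ are periodic and $C^1$-close to $1$. We denote their Fourier coefficients in $\theta$ by $\psi^\pm_j$.

When $y$ has length $L$, we have $\rho\tilde B=LA$, and we define
\begin{align*}
U(\zeta)&=e^{(\zeta+L)A}qe^{-\rho B}=e^{(\zeta-L)A}pe^{-\rho B},\\
\Psi(\zeta)&=1+\tau\Gamma+\sum_{j>0}\big(\psi^+_je^{j(\zeta-L)}+\psi^-_{-j}e^{-j(\zeta+L)}\big),\\
G(\zeta)&=U(\zeta)e^{\zeta D}\Psi(\zeta)e^{-\zeta D}.
\end{align*}
The map $G$ will represent the period map, and $U$ carries its monodromy. Note that $U(0)=U^0$ and $U(\pm L)^{[\pm L]}=U^\pm$.

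Replacing $e^{-L}$ by $\tau^M$, the quantities $\Psi(0)$, $\Psi'(0)$, and $\Psi(\zeta\pm L)$ for $\zeta\in\Aa^\pm$, become analytic functions of $(\beta,y)$, defined for all small $y$. The last ones are analytic in every $C^l$ norm on $\Aa^\pm$. The same then holds for
\begin{gather*}
G(0)=U^0\Psi(0),\qquad G'(0)=AU^0\Psi(0)+U^0\big([D,\Psi(0)]+\Psi'(0)\big),\\
G^\pm(\zeta)=e^{\zeta A^\pm}U^\pm e^{\zeta D}\Psi(\zeta\pm L)e^{-\zeta D}.
\end{gather*}
We let $\Rr$ be the value at $\lambda=-1$ of $[G^\pm]_\R^{-1}d[G^\pm]_\R$. It is periodic, since $e^{2\pi iA^\pm}\in\Gg_\R$.

We have $\tilde B-B=O(\tau^2)$, and $U^0=1$ when $\tilde B=B$. Therefore
\begin{equation}\label{mid}
G(0)=1+\tau\Gamma+O(\tau^2),\qquad G'(0)=\tau(B+[D,\Gamma])+O(\tau^2).
\end{equation}
Let $P$ be the projection on the degrees $\leq-2$ in $\lambda$. The equation $\Nn=0$ is the following system, where $j,h>0$:
\begin{gather}
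\psi^\pm_0=1+\tau\Gamma,\qquad\psi^-_j=\tau^{2Mj}\psi^+_j,\qquad\psi^+_{-j}=\tau^{2Mj}\psi^-_{-j},\label{N1}\\
A^\pm_0=\tau B,\qquad A^+_h=\tau^{2Mh}A^-_h,\qquad A^-_{-h}=\tau^{2Mh}A^+_{-h},\label{N2}\\
\tau^{-1}\big([G(0)]_\R-1\big)_0=0,\qquad\tau^{-1}P\big(G(0)^{-1}G'(0)\big)=0.\label{N3}
\end{gather}
We read \eqref{N1} in $\ell^2(\Lambda)$. By \eqref{mid}, the left-hand sides of \eqref{N3} are analytic across $\tau=0$.

\begin{lem}\label{Usmall}
If $(\beta,y)$ is small and $y$ has length $L$, then $U(\zeta)^{[s]}$ is close to $1$ for $|s|\leq L$ and $|\theta|\leq4\pi$, uniformly in $L$.
\end{lem}

\begin{proof}
The definition of $A$ gives
$$\|A^{[s]}\|\leq\tau\|B\|+Ce^{-(L-|s|)}(\|A^+\|+\|A^-\|).$$
So $(L-|s|+4\pi)\|A^{[s]}\|$ is small. For $s\leq0$ we use the first expression of $U$, in which $q^{[s]}$ is close to $1$. For $s\geq0$ we use the second one, in which $p^{[s]}$ is close to $1$.
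\end{proof}

\subsection{Proof of proposition \ref{neck}}

\subsubsection{The linearization}

Property 1 is open, so it is enough to check it at the origin. We can disregard the two real variables and take $\tau=\rho=0$. Then \eqref{N1} does not involve $B$ or $\Gamma$. To first order, $\Psi^\pm-1$ is the projection on $\Lambda^-$ of $\sum e^{-ih\theta}C_h^\pm$. For $C^-$ this involves only the modes $j\geq0$, and for $C^+$ only the modes $j\leq0$. These are the modes that occur in \eqref{N1}. Hence the linearization of \eqref{N1} controls the norms of $C^\pm$.

By \eqref{mid}, the linearization of \eqref{N3} controls $\Gamma_0$, $PB$, and $P\Gamma_h$ for $h\neq0$. Since $B\in i\Omega$, it controls $B$ and $\Gamma$ up to their coefficients of $\lambda^{-1}$. This proves 1.

\subsubsection{From the equations to a current}

Assume the hypotheses of 2. By \eqref{N2}, $A^\pm=A^{[\pm L]}$. By \eqref{N1}, $\Psi$ is holomorphic on $Z_L$, with boundary values $\Psi^\pm$. Its series converges absolutely and is close to $1$. By lemma \ref{Usmall}, $G(\zeta)^{[s]}$ is close to $1$ for $|\theta|\leq 4\pi$. We can thus define $\Phi$ by
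$$\Phi(\zeta)^{[s]}=\big[G(\zeta)^{[s]}\big]_\R.$$
This is the unique element of $\Gg_\R$ in $G(\zeta)\Gg^+$. In particular, $\Phi(\zeta+2\pi i)=e^{2\pi iA}\Phi(\zeta)$.

Let $\Phi^\pm$ be the frame of $\beta^\pm$ that extends $F^\pm$. By lemma \ref{horiz}, the function
$$\big[e^{-\zeta D}(U^\pm)^{-1}e^{-\zeta A^\pm}\Phi^\pm(\zeta)e^{\zeta D}\big]_-$$
is holomorphic on the collar. It agrees with $\Psi(\zeta\pm L)$ on $s=0$, hence everywhere. So $\Phi^\pm(\zeta)=\Phi(\zeta\pm L)^{[\pm L]}$, and $\beta=\Rr(\beta,y)$ on $\Aa^\pm$.

It follows that the holomorphic function $P(G^{-1}G')$ vanishes near the ends, hence identically. So $\Phi$ is horizontal, and by lemma \ref{horiz} it is a frame of a harmonic current. This proves 2.

\subsubsection{From a current to the equations}

Let $\alpha$ satisfy the bound in 3. We first choose a frame, by Levinson's method. Along $\theta=0$, the equation for $X(s)=\Phi(s)^{[s]}-1$ is
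$$X'=-[D,X]+(1+X)\,\alpha_\lambda(\p_s)^{[s]}.$$
We impose $X_h(-L)=0$ for $h>0$, $X_h(L)=0$ for $h<0$, and $X_0(0)=0$. With these conditions, the inverse of $\frac d{ds}+h$ is bounded for the norm $\sup_se^{\delta(L-|s|)}\|X(s)\|$, uniformly in $L$. For $h=0$ this uses $\delta>0$, and for $h\neq0$ it uses $\delta<1\leq|h|$.

If $\eps_3$ is small, the contraction principle gives a solution in $\Omega\cap H^2(S^1)$, of norm $O(\eps_3)$. Integrating in $\theta$, we obtain a frame such that
\begin{equation}\label{lev}
\Phi(\zeta)^{[s]}-1=O\big(\eps_3e^{-\delta(L-|s|)}\big),\qquad|\theta|\leq4\pi.
\end{equation}

Let $A'=\frac1{2\pi i}\log(\Phi(2\pi i)\Phi(0)^{-1})$. We take $y$ of length $L$, with $C^\pm=X(\pm L)$ and $B=A'_0/\tau$. By \eqref{lev}, the logarithm commutes with the conjugations by $e^{\pm LD}$, so $A^\pm=(A')^{[\pm L]}$. Hence $A=A'$ and \eqref{N2} holds. Moreover, $B=O(e^{-\delta L}/\tau)$ tends to $0$.

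By \eqref{lev} and lemma \ref{Usmall}, the function
$$\big[e^{-\zeta D}U(\zeta)^{-1}\Phi(\zeta)e^{\zeta D}\big]_-$$
is defined. It is holomorphic and periodic, with boundary values $\Psi^\pm$. Its mean over the circle $s=0$ is $1+O(Le^{-\delta L})$. We write this mean as $1+\tau\Gamma$, so that $\Gamma$ tends to $0$. Laurent expansion shows that \eqref{N1} holds and that the function equals $\Psi$.

Thus $G\in\Phi\Gg^+$. The first equation of \eqref{N3} says that $X_0(0)=0$, and the second one follows from horizontality. Finally, $C^\pm$ is $O(\eps_3)$ in $H^2(S^1)$, which embeds compactly in $\Lambda$. This proves 3. \qed

\section{Degenerations of Willmore surfaces}\label{sec_deg}

We show that a sequence of Willmore surfaces splits into convergent pieces, discs, and cylinders to which proposition \ref{neck} applies.

\begin{prop}\label{degen}
Let $f_k:\Sigma_k\to\R^n$ be Willmore surfaces of genus $g\geq1$ and bounded energy, with currents $\alpha_k$. After extraction, there are finitely many compact connected surfaces $X_v$, a finite set $S$ of interior points, and $0<\delta\leq\frac12$ such that the following holds.
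\begin{enumerate}
\item The Riemann surface $\Sigma_k$ is obtained by attaching cylinders $Z_{L_{a,k}}$, with $L_{a,k}\to\infty$, to the boundary circles of the $X_v$, using fixed coordinates. The complex structure on $\bigsqcup X_v$ is $J(b_k)$. Here $b_k$ converges in a finite-dimensional space, and $J(b)$ is analytic in $b$ and independent of $b$ near $S$ and near the boundary.
\item There are $g_{v,k}\in O(n+1,1)$ such that $g_{v,k}^{-1}\alpha_kg_{v,k}$ converges smoothly on compact subsets of $X_v\setminus S$, extended by half-infinite cylinders.
\item For each cylinder $a$, there are $g_{a,k}\in O(n+1,1)$ and a diagonalizable matrix $D_a$ with integer eigenvalues such that
$$\big|e^{-sD_a}g_{a,k}^{-1}\,\alpha_k\,g_{a,k}e^{sD_a}\big|\leq Ce^{-\delta(L_{a,k}-|s|)}.$$
If $X_v$ is attached at $s=\pm L_{a,k}$, then $g_{v,k}^{-1}g_{a,k}e^{\pm L_{a,k}D_a}$ converges in $O(n+1,1)$.
\end{enumerate}
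\end{prop}

The proof occupies the whole section. Constants are independent of $k$, and we often omit this index.

\subsection{Local estimates}

By Gauss--Bonnet, $\int|\II|^2dA$ is bounded. We use Rivi\`ere's $\eps$-regularity theorem (\cite{Riv}; see theorem I.1 in \cite{BR}) in the following form.

\begin{thm}\label{epsreg}
There is $\eps_0=\eps_0(n)>0$ with this property. Let $f$ be a conformal Willmore immersion of the unit disc, with induced metric $e^{2w}|dz|^2$. Assume that $\int|\nabla w|\leq C_0$ and $\kappa^2=\int|\II|^2dA<\eps_0$. Then, on the disc of radius $\frac12$, the derivatives of order $l\geq1$ of the tangent plane are bounded by $C(n,l,C_0)\kappa$.
\end{thm}

The function $\Delta w=-e^{2w}K$ is quadratic in the first derivatives of the tangent plane. So all derivatives of $w-w(0)$ and of $e^{-w(0)}(f-f(0))$ are bounded on a smaller disc. By \eqref{dnu}, the current of this normalized immersion is $O(\kappa)$ there.

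\subsubsection{The conformal structures}

Mark one point on $\Sigma_k$. After extraction, $\Sigma_k$ converges to a stable nodal curve. We can also assume that the measures $|\II|^2dA$ converge weakly in the total space of its Kuranishi family. Let $S$ be the finite set of smooth points of mass at least $\eps_0$.

The Kuranishi family can be obtained by plumbing at the nodes and by deforming the complex structure with finitely many Beltrami differentials, supported away from $S$ and from the nodes (see \cite{Wol}). The argument of a plumbing parameter can be absorbed by a shear of the complex structure in a fixed annulus. This gives a description as in 1.

We equip $\Sigma_k$ with conformal metrics $h_k$, which converge on the compact pieces and equal $ds^2+d\theta^2$ on the cylinders. We write $e^{2w}h_k$ for the induced metric. The next estimate is a weak form of one of Laurain and Rivi\`ere (see \cite{LR}). We prove it by the truncation argument of Boccardo and Gallou\"et.

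\begin{lem}\label{gradw}
The integral of $|\nabla w|$ over any $h_k$-ball of radius $1$ is uniformly bounded.
\end{lem}

\begin{proof}
By the Liouville equation, $\Delta w$ is bounded in $L^1(\Sigma_k)$. Let $\mathbb B$ be a ball of small fixed radius, and let $c$ be a median of $w$ on $\mathbb B$. Testing $\Delta w$ against the truncation $w_T$ of $w-c$ at $\pm T$ gives $\int_{\Sigma_k}|\nabla w_T|^2\leq CT$. The Sobolev--Poincar\'e inequality gives $\int_{\mathbb B}w_T^4\leq CT^2$. So $\mathbb B\cap\{|w-c|\geq T\}$ has area at most $CT^{-2}$. By Cauchy--Schwarz, the integral of $|\nabla w|$ over $\mathbb B\cap\{T\leq|w-c|<2T\}$ is at most $CT^{-1/2}$. We sum over $T=2^j$, $j\geq0$. The set $|w-c|<1$ contributes a bounded amount.
\end{proof}

\subsubsection{The necks}

On a cylinder, put $\kappa(s)^2=\int_{[s-1,s+1]\times S^1}|\II|^2dA$. Let $\eps_1>0$ be small, to be fixed below. The set where $\kappa>\eps_1$ is covered by a bounded number of unit intervals. After extraction, we can group these into clusters of bounded length whose mutual distances tend to infinity. We add a cylinder of fixed length around each cluster to the compact pieces, and we add its concentration points to $S$.

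Enlarging the compact pieces by a fixed amount, we still have 1, and now $\kappa\leq\eps_1$ within distance $1/\eps_1$ of each remaining cylinder. We call these cylinders \emph{necks}.

Choose a point in each $X_v\setminus S$, and let $p_v$ and $r_v$ be the values of $f$ and $e^w$ there. By theorem \ref{epsreg} and lemma \ref{gradw}, $(f-p_v)/r_v$ subconverges smoothly to an immersion away from $S$. This proves 2, where $g_v$ is the similarity $x\mapsto p_v+r_vx$.

Consider normalized immersions centered at points of necks, with $\eps_1\to0$. A limit is a conformal immersion of the infinite cylinder into a plane. Its function $w$ is harmonic with bounded gradient, hence equals $ms$ up to a constant. So the limit is $e^{m\zeta}$ up to a similarity, and periodicity forces $m$ to be a non-zero integer. Lemma \ref{gradw} bounds $m$.

Let $\bar w(s)$ be the mean of $w$ over a circle. For small $\eps_1$, it follows that $|\bar w'-m|\leq\frac14$ along each neck, for some bounded integer $m\neq0$. Changing $\zeta$ to $-\zeta$ if needed, we assume that $m\geq1$. We put
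$$r(s)=e^{\bar w(s)}/m,\qquad p=f(-L).$$
Since $r$ grows exponentially, $|f-p|\leq Cr(s)$. The current of $(f-p)/r(s)$ is therefore $O(\kappa(s))$ on the circle at height $s$.

\subsection{Decay along the necks}

\subsubsection{The sign of the flux}

As $d(\alpha'-\alpha'')=0$, the \emph{flux}
$$\mathbf c=\int_0^{2\pi}\alpha(\p_s)\,d\theta\in\mathfrak{so}(n+1,1)$$
of a neck does not depend on $s$. We consider its dilation component $\varphi=-\langle\mathbf c\hat p,\infty\rangle$, which is invariant under similarities. Computing $\mathbf c$ at $s=0$ and at $s=L$ gives
\begin{equation}\label{fluxbd}
|\varphi|\leq C\kappa(0),\qquad|\langle\mathbf cx,\infty\rangle|\leq C|x|/r(L)\quad\text{for }x\in\R^n.
\end{equation}

\begin{lem}\label{sign}
If $\eps_1$ is small enough, the following holds. Let $|s|\leq L-1/\eps_1$, with $\kappa(s)>0$ and $\kappa(s')\leq e^{|s'-s|/2}\kappa(s)$ for all $s'\in[-L,L]$. Then $\varphi\geq\eps_1\kappa(s)^2$.
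\end{lem}

\begin{proof}
Otherwise we have a sequence of counterexamples, with $\eps_1\to0$ and $m$ fixed. By a similarity, we arrange that $p=0$, that $r(s)=1$, and that the normal space at $\zeta=s$ is a fixed space $E$. Let $\sigma$ be the coordinate along the cylinder, centered at $s$. After extraction, $f$ converges locally smoothly to $z=e^{m(\sigma+i\theta)}$ in $E^\perp\cong\C$. There is no additive constant, because $|f|\leq Cr$.

Let $\psi$ be the $E$-component of $f$, divided by $\kappa(s)$. By theorem \ref{epsreg}, the tangent planes at height $\sigma$ are within $C\kappa(s)e^{|\sigma|/2}$ of $E^\perp$. So $|d\psi|\leq Ce^{m\sigma+3|\sigma|/4}$, and the higher derivatives are locally bounded. The function $\psi$ vanishes at $\zeta=-L$. Integrating from there, we get
$$|\psi|\leq Ce^{m\sigma+3|\sigma|/4}.$$
We pass to a smooth limit, still denoted by $\psi$. Locally, the surfaces are graphs of small functions over $E^\perp$. Hence, with derivatives taken in the coordinate $z$,
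$$\frac\II{\kappa(s)}\to\mathrm{Hess}\,\psi,\qquad\frac H{\kappa(s)}\to\tfrac12\Delta\psi,\qquad\frac{f^\perp}{\kappa(s)}\to\psi-|z|\p_{|z|}\psi.$$
In particular, $\mathrm{Hess}\,\psi\neq0$. The Willmore equation $\Delta^\perp H=O(|\II|^3)$ gives $\Delta^2\psi=0$.

On the mode $e^{ij\theta}$, this is an ordinary differential equation in $\sigma$, with integer exponents $\pm j$ and $2m\pm j$. The growth bound only allows the exponent $m$, which occurs for $|j|=m$ and is then double. Therefore
$$\psi=\ell_0(z)+\ell(z)\log|z|,$$
where $\ell_0,\ell:\C\to E$ are real linear and $\ell\neq0$. We compute $\frac12\Delta\psi=\ell/|z|^2$ and $\psi-|z|\p_{|z|}\psi=-\ell$. By \eqref{wronsk}, $\sigma_\infty/\kappa(s)\to-\ell/|z|^2$ and $\sigma_o/\kappa(s)\to\frac12\ell$. Hence
$$\frac\varphi{\kappa(s)^2}\to2m\int_0^{2\pi}\frac{|\ell(z)|^2}{|z|^2}\,d\theta>0,$$
a contradiction.
\end{proof}

We now fix $\eps_1$. Given $s$, let $s_*$ maximize $e^{-|s'-s|/2}\kappa(s')$ over $s'\in[-L,L]$. Then $s_*$ satisfies the growth assumption of lemma \ref{sign}, and $\kappa(s)\leq e^{-|s-s_*|/2}\kappa(s_*)$. Unless $\kappa$ vanishes identically, either the lemma applies at $s_*$, or $s_*$ is within $1/\eps_1$ of an end. In all cases,
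\begin{equation}\label{dicho}
\kappa(s)^2\leq C\big(\max(\varphi,0)+e^{-(L-|s|)}\big).
\end{equation}
Together with \eqref{fluxbd}, this implies
\begin{equation}\label{lower}
\varphi\geq-Ce^{-L/2}.
\end{equation}

\subsubsection{Balancing}

The upper bound for $\varphi$ uses the fact that $\Sigma_k$ is closed.

\begin{lem}\label{upper}
There is $0<\delta\leq\frac12$ such that $\varphi\leq Ce^{-2\delta L}$ on every neck, for large $k$.
\end{lem}

\begin{proof}
Fix a neck, with data $p$ and $L$. Give each piece $X_v$ the height $\log(|p_v-p|+r_v)$. By 2, the piece at the end $\pm L_a$ of a neck $a$ has height
$$\log\big(|p_a-p|+r_a(\pm L_a)\big)+O(1).$$
For the fixed neck, the two heights differ by at least $L$. Between them there is thus an interval $(t_-,t_+)$ of length at least $cL$ that contains no height. Here $c>0$ depends only on the number of pieces.

Let $\mathcal I$ be the set of necks joining a piece of height $\leq t_-$ to a piece of height $\geq t_+$. It contains the fixed neck. If $a\in\mathcal I$, the low piece is at the end $-L_a$, because $r_a$ is increasing. So Stokes' formula gives $\sum_{a\in\mathcal I}\mathbf c_a=0$. Moreover, for $a\in\mathcal I$,
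$$|p_a-p|+r_a(-L_a)\leq Ce^{t_-},\qquad r_a(L_a)\geq C^{-1}e^{t_+}.$$
In particular, $L_a\geq c'L$ for some $c'>0$.

The vector $\hat p_a-\hat p$ equals $p_a-p$ modulo $\infty$, and $\langle\mathbf c_a\infty,\infty\rangle=0$. By \eqref{fluxbd},
$$\sum_{a\in\mathcal I}\varphi_a=-\sum_{a\in\mathcal I}\langle\mathbf c_a(p_a-p),\infty\rangle=O(e^{-cL}).$$
By \eqref{lower}, each term on the left is at least $-Ce^{-c'L/2}$. The lemma follows.
\end{proof}

\begin{proof}[End of the proof of proposition \ref{degen}]
By \eqref{dicho} and lemma \ref{upper},
$$\kappa(s)\leq Ce^{-\delta(L-|s|)}.$$
The number $2\pi\bar w'(s)$ is the total geodesic curvature of the circle at height $s$. Along this circle, the tangent plane is $O(\kappa(s))$-close to a fixed plane in the $C^1$ norm. The projection of the circle on that plane has rotation number $m$. So $\bar w'-m=O(\kappa)$, and $r(s)$ is uniformly comparable to $r(0)e^{ms}$.

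Let $g_a$ be the similarity $x\mapsto p+r(0)x$, and let $e^{sD_a}$ be the dilation of ratio $e^{ms}$. The form estimated in 3 is the current of $(f-p)/(r(0)e^{ms})$, which is $O(\kappa(s))$. By 2, the similarities $g_v^{-1}g_ae^{\pm LD_a}$ stay in a compact set, so they converge after extraction.
\end{proof}

\section{Finiteness of the spectrum}\label{sec_fin}

We prove theorem \ref{thmA}. By theorem \ref{thmB} we may assume that $g\geq1$. Suppose that $f_k$ are Willmore surfaces of genus $g$ whose energies are bounded and pairwise distinct. We will extract a subsequence on which the energy takes finitely many values.

Apply proposition \ref{degen} and fix an integer $M>1/\delta$. We shorten each neck by a fixed amount, so that the constant in proposition \ref{degen}.3 is less than $\eps_3$. Proposition \ref{neck} then provides points $y_{a,k}$, which converge after extraction. On $X_v$, we write $\alpha_{v,k}=g_{v,k}^{-1}\alpha_kg_{v,k}$.

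\subsection{The concentration points}

Around a point of $S\cap X_v$, take a coordinate disc $|z|<2$ in which $J(b)$ is constant. We choose these discs disjoint. Let $\Phi_k$ be the frame of $\alpha_{v,k}$ with $\Phi_k(1)=1$. On the punctured disc, it converges to a single-valued frame $\Phi_\infty$.

By proposition \ref{poles}, there are radii $0<r_0<r_1<r_2<r_3<r_4<1$ such that $\Phi_\infty$ factors on $r_0\leq|z|\leq r_4$. So does $\Phi_k$ for large $k$. Let $\gamma$ be the circle $|z|=r_3$. The integrals $\int_\gamma\vartheta_k$ converge, and the energy inside $\gamma$ is bounded. By proposition \ref{poles} again, the number $d$ of poles of $\Phi_k$ inside $\gamma$, counted with multiplicity, is bounded.

After extraction, $d$ is constant and the polynomials $Q_k=\prod(z-p)^{m_p}$ of degree $d$ converge. Their roots lie in $|z|\leq r_0$, and $Q_k\Phi_{k,-}$ is holomorphic inside $\gamma$.

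Let $\alpha$ be any continuous form close to the limit on $r_1\leq|z|\leq\frac32$, and let $Q$ be a monic polynomial close to $Q_\infty$. Integrating $\Phi^{-1}d\Phi=\alpha_\lambda$ radially from $z=1$, then once around $\gamma$, defines $\Phi$ and $\Phi_-$ along $\gamma$. They are analytic in $\alpha$. We consider the equations
\begin{equation}\label{disc}
\Phi\text{ closes up along }\gamma,\qquad\int_\gamma z^jQ\Phi_-\,dz=0\quad(j\geq0).
\end{equation}
The second one says that a projection of $Q\Phi_-$ vanishes in $L^2(\gamma,\Lambda)$.

For $r_1\leq|z|\leq r_2$, put
$$\hat\Phi_-(z)=\frac1{2\pi i\,Q(z)}\int_\gamma\frac{Q(z')\Phi_-(z')}{z'-z}\,dz',\qquad\hat\Phi=\Phi_\infty\big[\Phi_\infty^{-1}\hat\Phi_-\Phi_{\infty,+}\big]_\R.$$
At the limit, the expression between brackets equals $1$, so $\hat\Phi$ is well defined nearby. Let $\Rr(\alpha,Q)$ be the value of $\hat\Phi^{-1}d\hat\Phi$ at $\lambda=-1$. This map is analytic, with values in $H^3$. For large $k$, the pair $(\alpha_{v,k},Q_k)$ satisfies \eqref{disc}, and $\alpha_{v,k}=\Rr(\alpha_{v,k},Q_k)$ on $r_1\leq|z|\leq r_2$.

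\subsection{Reduction to finite dimension}

Let $X$ be the disjoint union of the $X_v$, with the collars of the necks attached and the discs $|z|<r_1$ removed. Let $\Aa\subset X$ be the union of the half-collars $\Aa^\pm$ and of the annuli $r_1\leq|z|\leq r_2$. It is a neighborhood of $\p X$.

We consider the unknown
$$\mathbf x=\big(\alpha,\,b,\,(Q),\,(y_a),\,(\mathbf k_a^\pm)\big).$$
Here $\alpha$ is an $M_N(\R)$-valued $1$-form of class $H^2$ on $X$, there is one monic polynomial $Q$ for each point of $S$, and $\mathbf k_a^\pm\in GL_N(\R)$. On the collars we set $\beta_a^\pm=(\mathbf k_a^\pm)^{-1}\alpha\,\mathbf k_a^\pm$.

Our surfaces give a sequence $\mathbf x_k$, with $\mathbf k_a^\pm=g_{v,k}^{-1}g_{a,k}e^{\pm L_{a,k}D_a}$. It converges to some $\mathbf x_\infty$. For large $k$, it satisfies the following analytic system $\mathcal F(\mathbf x)=0$:
\begin{itemize}
\item $\alpha$ is a trace-free conformal harmonic current for $J(b)$, the equations being read in $H^1(X)$;
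\item $\Nn(\beta_a,y_a)=0$ for each neck, and \eqref{disc} holds for each point of $S$;
\item $\alpha=\Rr(\alpha,Q)$ on the annuli, and $\beta_a=\Rr(\beta_a,y_a)$ on the half-collars, in $H^2(\Aa)$.
\end{itemize}

\begin{lem}\label{fredholm}
The differential of $\mathcal F$ at $\mathbf x_\infty$ has finite-dimensional kernel and closed range.
\end{lem}

\begin{proof}
We must bound a tangent vector $\dot{\mathbf x}$ by $C\|d\mathcal F(\dot{\mathbf x})\|$, up to the norm of its image under a compact operator. The finite-dimensional variables need no argument.

The map $\Nn$ depends on $\alpha$ through the compact embedding $H^2\subset C^0$. So proposition \ref{neck}.1 gives the bound for the $\dot y_a$. The maps $\Rr$ take values in $H^3$, so their differentials are compact with values in $H^2$. This gives the bound for $\|\dot\alpha\|_{H^2(\Aa)}$. Finally, the interior elliptic estimate for the harmonic current equations gives
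$$\|\dot\alpha\|_{H^2(X)}\leq C\big(\|d\mathcal F(\dot{\mathbf x})\|+\|\dot\alpha\|_{H^2(\Aa)}+\|\dot\alpha\|_{H^1(X)}+|\dot b|\big).\qedhere$$
\end{proof}

By lemma \ref{LS}, the solutions near $\mathbf x_\infty$ form a subset $\Zz$ of a closed ball in a finite-dimensional analytic submanifold. This subset is defined by finitely many functions that are analytic near the ball.

\subsection{A definable family}

Let $\tilde\Zz$ be the set of tuples $(\mathbf x,(L_a),(g_v),(g_a))$, with $\mathbf x\in\Zz$, $L_a\geq3$ and $g_v,g_a\in GL_N(\R)$, subject to three conditions. The first two are:
\begin{enumerate}
\item each $y_a$ has length $L_a$;
\item $\mathbf k_a^\pm=g_v^{-1}g_ae^{\pm L_aD_a}$, where $X_v$ is the piece at the end $\pm$ of $a$.
\end{enumerate}
Under these conditions, let $\Sigma'$ be the Riemann surface obtained by attaching the cylinders $Z_{L_a}$ to the $X_v$ and removing the interiors of the circles $\gamma$. Proposition \ref{neck}.2 gives a harmonic current $\alpha_a$ on each cylinder. It is conformal, since its holomorphic quadratic differential vanishes on the collars. By the second condition, the forms $g_v\alpha g_v^{-1}$ and $g_a\alpha_ag_a^{-1}$ glue to a conformal harmonic current $\tilde\alpha$ on $\Sigma'$. The last condition is:
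\begin{enumerate}
\item[3.] the flat connection $d+\tilde\alpha$ has trivial holonomy.
\end{enumerate}

The fundamental group of $\Sigma'$ is generated by finitely many loops, made of fixed arcs in $X$ and of the segments $\theta=0$ of the cylinders. Transport along a fixed arc is an analytic function of $\mathbf x$, conjugated by $g_v$. Transport along a segment is the value at $\lambda=-1$ of
$$g_ae^{-L_aD_a}(1+C_a^-)^{-1}e^{2L_aD_a}(1+C_a^+)e^{-L_aD_a}g_a^{-1}.$$
Hence $\tilde\Zz$ is definable in $\R_{\mathrm{an,exp}}$. For large $k$, the surface $f_k$ gives a point of $\tilde\Zz$; the last condition holds because $\alpha_k=u_k^{-1}du_k$.

On $\tilde\Zz$ we define
$$\Ss=\Ee(\tilde\alpha,\Sigma')-\frac1{2\pi i}\sum_\gamma\int_\gamma\vartheta.$$
Neither term is affected by constant conjugations.

\begin{prop}\label{const}
The function $\Ss$ takes finitely many values on $\tilde\Zz$.
\end{prop}

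\begin{proof}
Consider an analytic arc in $\tilde\Zz$, with parameter $t$. By stretching the middle of each cylinder, we identify the surfaces $\Sigma'$ with a fixed surface, whose complex structure is constant near the boundary. By the last condition, $\tilde\alpha=u^{-1}du$, where $u$ depends smoothly on $t$. Since $\p\Sigma'=-\sum\gamma$, equation \eqref{firstvar} gives
$$\frac d{dt}\Ee(\tilde\alpha,\Sigma')=\frac1{8\pi i}\sum_\gamma\int_\gamma\Tr\big(u^{-1}\p_tu\,(\tilde\alpha'-\tilde\alpha'')\big).$$
By \eqref{disc}, proposition \ref{across} applies around each $\gamma$. The right-hand side is therefore $\frac1{2\pi i}\sum_\gamma\frac d{dt}\int_\gamma\vartheta$, and $\Ss$ is constant along the arc.

By theorem \ref{omin}, $\tilde\Zz$ is a finite union of connected analytic manifolds. Two points of one of them are joined by a chain of analytic arcs, so $\Ss$ is constant on each.
\end{proof}

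\begin{proof}[End of the proof of theorem \ref{thmA}]
By proposition \ref{poles}, $\Ee(\alpha_k,\Sigma_k)$ is the value of $\Ss$ at the point given by $f_k$, plus the sum of the integers $d$. These integers do not depend on $k$. By proposition \ref{const} and \eqref{WE}, $W(f_k)$ takes finitely many values along our subsequence. This contradicts the choice of the $f_k$.
\end{proof}

\appendix
\section{Analytic families and definable sets}

This appendix states the three general facts used in the text.

\begin{thm}[Gohberg--Sigal, \cite{GS}]\label{GSthm}
Let $T(z)$ be a holomorphic family of Fredholm operators on a disc, invertible at some point. Then it is invertible off a closed discrete set. At a point of this set, the residue of $T^{-1}dT$ has finite rank and its trace is a positive integer $m$. The inverse $T^{-1}$ has a pole of order at most $m$ there.
\end{thm}

\begin{lem}\label{LS}
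Let $\mathcal F$ be a real analytic map between open subsets of Hilbert spaces, with $\mathcal F(x)=0$. Assume that $d_x\mathcal F$ has finite-dimensional kernel and closed range. Then, near $x$, the set $\mathcal F^{-1}(0)$ is contained in a finite-dimensional analytic submanifold, in which it is defined by finitely many analytic functions.
\end{lem}

\begin{proof}
Compose $\mathcal F$ with the orthogonal projection on the range of $d_x\mathcal F$. The result is a submersion at $x$, and its zero set is the required submanifold. The restriction of $\mathcal F$ to it extends holomorphically to a complex neighborhood of $x$. The common zero set of any family of holomorphic functions on this neighborhood is locally defined by a finite subfamily. We apply this to the components of $\mathcal F$.
\end{proof}

The structure $\R_{\mathrm{an,exp}}$ is the ordered field $\R$, expanded by the exponential and by the restrictions to compact cubes of functions that are analytic near these cubes.

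\begin{thm}[van den Dries--Miller, \cite{DM}]\label{omin}
The structure $\R_{\mathrm{an,exp}}$ is o-minimal and admits analytic cell decomposition. In particular, every definable set is a finite union of connected real analytic submanifolds.
\end{thm}

\end{document}
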